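\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\G}{\mathbb{G}}
\newcommand{\X}{\mathbb{X}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\Uc}{\mathcal{U}}
\newcommand{\Vc}{\mathcal{V}}
\newcommand{\Cc}{\mathcal{C}}
\newcommand{\Ic}{\mathcal{I}}
\newcommand{\sfk}{\mathfrak{s}}
\newcommand{\CFL}{\mathcal{CFL}}
\newcommand{\CFLI}{\mathcal{CFLI}}
\newcommand{\lk}{\operatorname{lk}}
\newcommand{\PD}{\operatorname{PD}}
\newcommand{\Spinc}{\mathrm{Spin}^c}

\begin{document}

\title{An Involutive Surgery Formula for Links by Cabling}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Hendricks, Hom, Stoffregen and Zemke computed the conjugation involution on the Heegaard Floer complex of surgery on a knot in an $L$-space. Niemi-Colvin removed the $L$-space hypothesis for the involution on lattice homology, leaving open whether the two involutions agree. We prove an iterable surgery formula for the Heegaard Floer involution itself, valid in every rational homology sphere. It recovers the involutive complex of a surgery on an algebraically split link, with or without a knot in it, from one Alexander grading of the involutive link Floer complex of a cable. As a consequence, the full involutive Heegaard Floer complex of every rational homology sphere is algorithmically computable, as is the involutive knot Floer complex of every null-homologous knot in one. We also show that the lattice involution does not agree with the Heegaard Floer involution in general, even on homology.
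\end{abstract}

\tableofcontents

\section{Introduction}

The involution $\iota$ of Hendricks and Manolescu \cite{HM} is behind many results on homology cobordism, including the construction of a $\Z^\infty$ summand in the homology cobordism group \cite{DHST}. These applications need the pair $(CF^-(Y),\iota)$ over $\F[U]$, where $\F=\Z/2$. The complex $CF^-(Y)$ alone can be computed algorithmically \cite{MO,MOT}, and so can $\iota$ after setting $U=0$ \cite{HL}. The pair itself has been accessible only for special classes, chiefly almost rational plumbings \cite{DM}, surgeries on knots in $L$-spaces \cite{HHSZ}, and their connected sums \cite{HMZ}.

The known involutive surgery formulas cannot in general be iterated, since surgery on a knot in an $L$-space is rarely an $L$-space. Niemi-Colvin \cite{NC} found a formula that can be iterated for the reflection $\Ic$ on the lattice complex of a negative definite plumbing, but whether $\Ic$ models $\iota$ remained open. This paper gives an iterable formula for $\iota$ and answers the question about $\Ic$.

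\begin{theorem}\label{thm:algorithm}
There is an algorithm which, given a surgery description of a rational homology sphere $Y$ and a self-conjugate $\Spinc$ structure $\sfk$, computes $(CF^-(Y,\sfk),\iota)$ up to absolutely graded homotopy equivalence. Given also a null-homologous knot $P\subset Y$, it computes the knot Floer complex of $P$ over $\F[\Uc,\Vc]$ together with $\iota_P$. In particular $HFI^{\pm}$, $\underline d$ and $\overline d$ are computable for all rational homology spheres.
\end{theorem}

\begin{theorem}\label{thm:example}
Let $G$ be the negative definite tree in which a vertex of weight $-19$ is joined to three vertices of weight $-1$, each of which carries two leaves of weights $-2$ and $-3$. The integer homology sphere $Y_G$ has $\underline d(Y_G)=-2$, while the same invariant computed from the lattice complex with $\Ic$ is at most $-4$. No graded $\F[U]$-isomorphism from lattice homology to $HF^-(Y_G)$ intertwines $\Ic_*$ with $\iota_*$.
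\end{theorem}

Zemke \cite[Section 1.3]{ZemLattice} recorded the expectation that the two involutions differ on the chain level, and suggested that they might still agree on homology. Theorem \ref{thm:example} rules this out.

The tool behind Theorem \ref{thm:algorithm} is the following formula, whose notation is set up in Section \ref{sec:background}. We write $\CFLI$ for a link Floer complex with its involution, and $\A_C$ for the operation of taking the part in which the Alexander grading of the component $C$ is zero.

\begin{theorem}\label{thm:main}
Let $Y$ be a rational homology sphere with a spin structure $\sigma$. Let $P\cup K\subset Y$ be an algebraically split link, where $P$ is nonempty and the knot $K$ bounds a surface of genus $g$ disjoint from $P$. Let $n$ and $k$ be positive integers such that $n(k+1)$ is even and at least $2g$, and let $C$ be the $(k,nk+1)$-cable of $K$. Then
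\[
\CFLI\bigl(Y_n(K),P,\sigma+kK\bigr)\;\simeq\;\A_C\,\CFLI(Y,P\cup C,\sigma)\Bigl[\tfrac{nk^2-1}{4}\Bigr].
\]
\end{theorem}

The parity of $k$ selects the spin structure, and every spin structure on $Y_n(K)$ occurs. Taking $P$ to be an unknot gives $(CF^-(Y_n(K)),\iota)$. Because $Y$ and $P$ are unrestricted, the formula can be applied to one component of a surgery link after another. Theorem \ref{thm:links} records the result, for framings of both signs.

The case $k=1$ is the involutive large surgery formula of \cite{HM}, and the proof consists of making an arbitrary surgery large. We show that a spin cobordism moves the slope from $n$ to $n+1/k$ without changing the involutive complex. Up to a lens space summand, the new manifold is an integer surgery on $C$, with coefficient exceeding the genus of $C$. Each map in this argument is a cobordism map, so it commutes with the involutions by the naturality results already available. The Manolescu--Ozsv\'ath formula \cite{MO} is used only to show that these maps are equivalences, and for that we may forget the involutions. Reducible surgeries on cables were used earlier by Wu \cite{Wu} and by Hendricks and Mallick \cite{HMa} in the other direction, to compute concordance invariants of cables in $S^3$ from known surgery formulas.

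Section \ref{sec:background} collects the topological background. Section \ref{sec:slope} proves that the slope can be moved, and Section \ref{sec:verify} deduces the surgery formula and compares it with earlier ones. Section \ref{sec:grid} proves Theorem \ref{thm:algorithm}. Section \ref{sec:example} proves Theorem \ref{thm:example} and is independent of the preceding three sections.

\section{Topological background}\label{sec:background}

Throughout, $Y$ is a rational homology sphere and links are oriented. A link is \emph{algebraically split} if each component bounds a Seifert surface disjoint from the other components. Slopes and cables are measured using the Seifert framing, and $O$ denotes a split unknot.

\subsection{Spin structures and cables}

Let $\sigma$ be a spin structure on $Y$, let $K$ be null-homologous, and let $k\in\Z$. We write $\sigma+kK$ for the spin structure on the exterior of $K$ obtained by twisting $\sigma$ by $k\lk(\cdot,K)$ modulo $2$. We use the same symbol for its extension over a Dehn filling, which is unique if it exists. It extends over $Y_n(K)$ exactly when $n(k+1)$ is even. This is the usual description by characteristic sublinks, and it gives all spin structures on $Y_n(K)$. Every self-conjugate $\Spinc$ structure on a three-manifold comes from a spin structure, and we use one symbol for both.

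\begin{lemma}\label{lem:cable}
Let $K,g,n,k,C$ be as in Theorem \ref{thm:main} and put $q=nk+1$. Then $C$ bounds a surface of genus less than $kq$ disjoint from $P$. Moreover
\[
\bigl(Y_{kq}(C),\sigma+C\bigr)\cong\bigl(Y_{q/k}(K),\sigma+kK\bigr)\,\#\,\bigl(S^3_k(O),\sigma_{S^3}+O\bigr)
\]
by a diffeomorphism that is the identity on the exterior of $K$.
\end{lemma}

\begin{proof}
The standard surface built from $k$ copies of the given one has genus $kg+(k-1)(q-1)/2$. This is less than $kq$ by $k\bigl(n(k+1)/2+1-g\bigr)>0$.

By \cite[Section 7]{Gordon}, $Y_{kq}(C)$ is the sum of $Y_{q/k}(K)$ and a lens space, and the splitting takes place inside the surgered neighborhood of $K$. On the exterior of $K$ we have $\lk(\cdot,C)=k\lk(\cdot,K)$, which identifies the first spin structure.

The lens space and its spin structure depend only on the framed neighborhood of $K$, so to identify them we may take $K$ to be the unknot in $S^3$. Then $C$ is also the $(q,k)$-cable of the axis $O$ of $K$, so the other summand is $(S^3_{k/q}(O),\sigma_{S^3}+qO)$. Performing $-n$ Rolfsen twists changes the slope $k/q$ to $k$. If $k$ is odd, this lens space has only one spin structure. If $k$ is even, then $q$ is odd and $n$ is even, and an even number of twists preserves each spin structure on the exterior of $O$.
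\end{proof}

\subsection{Involutive link Floer complexes}\label{subsec:CFLI}

Give each component of an algebraically split link $P\subset Y$ two basepoints. The link Floer complex $\CFL(Y,P,\sfk)$ is a finitely generated free complex over
\[
R_P=\F[\Uc_1,\Vc_1,\dots,\Uc_{|P|},\Vc_{|P|}].
\]
It has two Maslov gradings and one Alexander grading for each component, and it is natural up to homotopy \cite{JTZ,ZemTQFT}. We normalize the Maslov gradings so that the top generator for an unlink in $S^3$ has degree zero. The symbol $[\delta]$ raises both by $\delta$.

A map is \emph{skew-linear} if it exchanges each $\Uc_j$ with $\Vc_j$. For $\sfk=\sigma$ self-conjugate, conjugation of Heegaard diagrams gives a skew-linear map $\eta$ that negates the Alexander gradings. Following it by a half rotation of each component along itself gives $\iota_P$. We write $\CFLI(Y,P,\sigma)$ for the pair $(\CFL(Y,P,\sigma),\iota_P)$. An \emph{equivalence} of such pairs is a homogeneous $R_P$-linear homotopy equivalence that commutes with the involutions up to skew-linear homotopy. The Alexander grading zero part of $\CFLI(Y,O,\sigma)$ is $(CF^-(Y,\sigma),\iota)$, with $U=\Uc\Vc$.

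For a pair $\Cc$ over $R_{P\cup C}$, let $\A_C\Cc$ be the subcomplex on which the Alexander grading of $C$ vanishes, with the restricted involution. We regard it as a pair over $R_P$. It is free and bounded above, as are all our complexes in this section, so a homogeneous quasi-isomorphism between any two of them is a homotopy equivalence.

We use the following results of Zemke. A cobordism $W$ with a $\Spinc$ structure $\sfk$ and a surface $\Sigma$ decorated by a dividing set induces a map of link Floer complexes, and these maps obey a composition law \cite{ZemTQFT}. The map $\eta$ intertwines this map with the one given by the conjugate decoration and the $\Spinc$ structure $\overline{\sfk}+\PD[\Sigma]$ \cite[Theorem 1.3]{ZemSum}. The latter fact is proved one handle at a time on Heegaard diagrams, and the proof is the same whether or not distinct components share their variables.

Suppose that $\Sigma$ consists of annuli with two dividing arcs running from end to end, and of disks with one dividing arc. Then half rotations carry the decoration to its conjugate. For such $\Sigma$ we conclude:
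\begin{equation}\label{eq:equivariance}
\text{if } \sfk=\overline{\sfk}+\PD[\Sigma],\text{ the cobordism map homotopy commutes with the involutions.}
\end{equation}

Finally, exchanging the $\alpha$ and $\beta$ curves dualizes the complex, the transition maps and $\eta$. Therefore
\begin{equation}\label{eq:duality}
\CFLI(-Y,-P,\sigma)\simeq\CFLI(Y,P,\sigma)^\vee,
\end{equation}
as in \cite{HM,ZemSum}. Here $\Cc^\vee=\operatorname{Hom}_{R_P}(\Cc,R_P)[1-|P|]$, with the dual involution.

\subsection{Large surgeries}

Let $P\cup K\subset Y$ be algebraically split. Attaching a two-handle along the dual knot of $Y_N(K)$ undoes the surgery and carries a meridian $O$ of the dual knot to $K$. This is a link cobordism from $(Y_N(K),P\cup O)$ to $(Y,P\cup K)$. Fix a $\Spinc$ structure on $Y$. Its extensions over the cobordism are indexed by the amount $s\in\Z$ by which they shift the last Alexander grading.

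\begin{theorem}[Large surgery theorem]\label{thm:large}
Fix $s$. For $N$ sufficiently large, the two-handle map is a homotopy equivalence from the part of $\CFL(Y_N(K),P\cup O)$ in which $O$ has Alexander grading $0$ to the part of $\CFL(Y,P\cup K)$ in which $K$ has Alexander grading $s$.
\end{theorem}

For $P=\emptyset$ this is \cite[Theorem 4.4]{OSknots}, and \cite[Section 12]{MO} treats multi-pointed diagrams. In the proof the surgery curve is wound around the meridian until, in the given $\Spinc$ structure, the small triangles give a bijection of generators. An area filtration then shows that the triangle map is an isomorphism. The basepoints of $P$ lie outside the winding region, so the small triangles miss them and the same proof works over $R_P$.

\begin{corollary}\label{cor:large}
For $P\ne\emptyset$ and $N$ sufficiently large, there is an equivalence
\[
\CFLI(Y_N(K),P,\sigma+K)\longrightarrow\A_K\,\CFLI(Y,P\cup K,\sigma)
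\]
of degree $(1-N)/4$.
\end{corollary}

\begin{proof}
Precede the cobordism above, with $s=0$, by the birth of $O$. The complex of $P\cup O$ is the cone of $\Uc_O\Vc_O+\Uc_1\Vc_1$ on $\CFL(Y_N(K),P)[\Uc_O,\Vc_O]$, and the birth map includes into the target of this cone. It is therefore a quasi-isomorphism onto the part where $O$ has Alexander grading zero. By Theorem \ref{thm:large} the composite is a homotopy equivalence.

The surface of the composite cobordism consists of $P\times I$ and one disk. The operation $\sfk\mapsto\overline{\sfk}+\PD[\Sigma]$ negates $s$, so \eqref{eq:equivariance} applies. The $\Spinc$ structure with $s=0$ restricts to $\sigma+K$ and has $c_1^2=-N$, which gives the degree.
\end{proof}

\section{Moving the surgery slope}\label{sec:slope}

Let $K\subset Y$ be null-homologous with meridian $\mu$, and let $n,k$ be positive integers. Attaching a two-handle to $Y_n(K)$ along $\mu$ with framing $-k$ gives a cobordism
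\[
W_{n,k}\colon Y_n(K)\longrightarrow Y_{n+1/k}(K).
\]
It is negative definite with $b_2=1$. We first recall the part of the link surgery formula needed to study its map.

\subsection{The link surgery complex}

Let $L\subset S^3$ be a framed link whose linking matrix has columns $\Lambda_i$. For a sublink $M\subset L$ and a vector $c$, put
\[
\kappa(M,c)=2c+\sum_{i\notin M}\Lambda_i .
\]
The following is \cite[Theorems 1.1 and 14.3]{MO}. We have replaced their index $\mathbf s$ by $c=\mathbf s-\frac12\sum_{i\in M}\Lambda_i$.

\begin{theorem}[Manolescu--Ozsv\'ath]\label{thm:MO}
The completion of $HF^-(S^3_\Lambda(L))$ is the homology of a complex $\X=\prod\X(M,c)$, where the product runs over the pairs with $\kappa(M,c)$ characteristic. It has these properties.
\begin{enumerate}
\item $\X(M,c)$ is homotopy equivalent to the completed part of $\CFL(S^3,L\setminus M)$ in Alexander gradings $(c_i)_{i\notin M}$.
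\item The components of the differential go from $(M,c)$ to the pairs $\bigl(M\sqcup M',\,c+\frac12\sum_{i\in M'}\pm\Lambda_i\bigr)$. For $M'=\{i\}$, write $v_i$ for the component with sign $-$ and $h_i$ for the one with sign $+$. Up to homotopy equivalences of their targets, these are the localizations at $\Vc_i$ and at $\Uc_i$.
\item Let $W$ be the two-handle cobordism from surgery on $L\setminus L_j$ to surgery on $L$. A $\Spinc$ structure on $W$ is a class of characteristic vectors modulo the $2\Lambda_i$ with $i\neq j$. The factors with $j\in M$ and $\kappa(M,c)$ in this class form a subcomplex, whose inclusion induces the cobordism map.
\end{enumerate}
\end{theorem}

\begin{lemma}\label{lem:support}
Suppose that $L_i$ bounds a surface of genus $g$ meeting the rest of $L$ in at most one point, and let $i\notin M$. On $\X(M,c)$, the map $v_i$ is a quasi-isomorphism if $c_i\ge g+\frac12$, and $h_i$ is a quasi-isomorphism if $c_i\le-g-\frac12$. If $c_i\le -g-\frac32$, then the image of $v_i$ in homology is divisible by $U$.
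\end{lemma}

\begin{proof}
Use a model of $\CFL(S^3,L\setminus M)$ freely generated by $\widehat{HFL}$. By the adjunction inequality for link Floer homology \cite{OSnorm}, the $i$th Alexander grading of each generator has absolute value at most $g+\frac12$. If $c_i\ge g+\frac12$, every monomial in grading $c_i$ has a nonnegative power of $\Vc_i$, even after localizing. So localization at $\Vc_i$ changes nothing. The statement for $h_i$ is symmetric. If $c_i\le-g-\frac32$, every monomial in grading $c_i$ contains $\Uc_i=(\Uc_i\Vc_i)\Vc_i^{-1}$. A cycle therefore maps to $\Uc_i\Vc_i$ times a cycle, and $\Uc_i\Vc_i$ acts on homology as $U$.
\end{proof}

\subsection{The map on closed manifolds}

\begin{proposition}\label{prop:closed}
Suppose that $K\subset Y$ bounds a surface of genus $g$ and that $n(k+1)\ge 2g$. For every $\Spinc$ structure $\sfk$ on $W_{n,k}$ with torsion first Chern class, the map
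\[
HF^-(Y_n(K),\sfk)\longrightarrow HF^-(Y_{n+1/k}(K),\sfk)
\]
is an isomorphism.
\end{proposition}

\begin{proof}
The modules are finitely generated and graded, so we may complete them. Present $Y$ as surgery on a link $L_0\subset S^3$. The Seifert surface of $K$ retracts to a graph, so we may assume it is disjoint from $L_0$. Apply Theorem \ref{thm:MO} to $L_0\cup K\cup\mu$, and let $\X$ now denote the summand for the $\Spinc$ structure on $Y_{n+1/k}(K)$.

\emph{Coordinates.} Assign to each factor $\X(M,c)$ the point $(x,y)$ determined by
\[
c_K=nx+y,\qquad c_\mu=x-ky .
\]
Neither $K$ nor $\mu$ links $L_0$. So a component of the differential changes $x$ by $\pm\frac12$ if it adds $K$ to $M$, changes $y$ by $\pm\frac12$ if it adds $\mu$ to $M$, and otherwise preserves these coordinates. The maps $v_K,v_\mu$ have the minus sign.

On the subcomplex determined by $\sfk$, the evaluation of $c_1(\sfk)$ on the generator of $H_2(W_{n,k};\mathbb Q)$ is a nonzero multiple of $nc_\mu-c_K=-(nk+1)y$. Hence this subcomplex is the line $y=0$. The condition that $\kappa(M,c)$ be characteristic then gives
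\[
\begin{aligned}
&y\in\Z\text{ if }\mu\in M, &&y\in\tfrac12+\Z\text{ if }\mu\notin M,\\
&x\in\tfrac k2+\Z\text{ if }K\in M,\qquad &&x\in\tfrac{k+1}2+\Z\text{ if }K\notin M.
\end{aligned}
\]
The quotient of $\X$ by the line $y=0$ is the direct sum of the parts $y>0$ and $y<0$. We show that the first is acyclic. The second is treated in the same way, with all signs reversed and the roles of $v$ and $h$ exchanged.

Within $y>0$, the factors with $x\ge k/2$ form a subcomplex $\X'$. Let $\X''$ be the quotient, consisting of the factors with $x\le (k-1)/2$.

\emph{$\X'$ is acyclic.} A factor of $\X'$ with $K\notin M$ has
\[
c_K=nx+y\ge\tfrac{n(k+1)}2+\tfrac12\ge g+\tfrac12,
\]
so $v_K$ is a quasi-isomorphism on it by Lemma \ref{lem:support}. Filter $\X'$ by the subcomplexes $x\ge k/2+j$ for integers $j\geq0$. The $j$th graded piece consists of the two columns $x=k/2+j$ and $x=k/2+j+\frac12$. The number $|M\setminus K|$ gives a finite filtration of this piece whose associated graded is a product of cones of maps $v_K$. Each graded piece is therefore acyclic. Since $\X'$ is a direct product, its filtration is complete, and so $\X'$ is acyclic.

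\emph{$\X''$ is acyclic.} The number $|M\setminus\mu|$ gives a finite filtration of $\X''$. Its associated graded is a product of complexes, on each of which $x$ is constant, of the form
\[
\operatorname{Cone}\Bigl(h_\mu+v_\mu\colon\prod_{y=\frac12,\frac32,\dots}A_y\longrightarrow\prod_{y=1,2,\dots}B_y\Bigr).
\]
Here $h_\mu$ maps $A_y$ to $B_{y+1/2}$, and $v_\mu$ maps $A_y$ to $B_{y-1/2}$ for $y\ge\frac32$. On $A_y$ we have $c_\mu=x-ky\le-\frac12$, and $c_\mu\le-\frac32$ when $y\ge\frac32$. Apply Lemma \ref{lem:support} to the disk bounded by $\mu$. On homology, $h_\mu$ is an isomorphism between the two products and the image of $v_\mu$ is divisible by $U$. These products are $U$-adically complete, so $h_\mu+v_\mu$ is invertible by a geometric series. Thus $\X''$ is acyclic.
\end{proof}

\subsection{Adding the link and the involution}

\begin{proposition}\label{prop:slope}
Under the hypotheses of Theorem \ref{thm:main}, the link cobordism $(W_{n,k},P\times I)$ induces an equivalence of degree $\frac14$,
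\[
\CFLI\bigl(Y_n(K),P,\sigma+kK\bigr)\longrightarrow\CFLI\bigl(Y_{n+1/k}(K),P,\sigma+kK\bigr).
\]
\end{proposition}

\begin{proof}
The spin structure $\sigma+kK$ corresponds to the sublink $K$ if $k$ is odd and to the empty sublink if $k$ is even. This sublink remains characteristic when $\mu$ is added with framing $-k$. So the spin structure extends over $W_{n,k}$, and we use the associated $\Spinc$ structure. Each component of $P$ bounds a surface disjoint from $K\cup\mu$, so $\PD[P\times I]=0$. By \eqref{eq:equivariance} the cobordism map $F$ commutes with the involutions up to homotopy. It preserves the Alexander gradings. Its degree is $\frac14$, since $c_1=0$ and $W_{n,k}$ has Euler characteristic $1$ and signature $-1$.

It remains to see that $F$ is a quasi-isomorphism in each Alexander multigrading $s$. Fix $s$ and apply Theorem \ref{thm:large} to the components of $P$ in turn. Let $Z$ be the resulting large surgery on $P\subset Y$. The homology of the source and target of $F$ in grading $s$ is identified with $HF^-$ of $Z_n(K)$ and of $Z_{n+1/k}(K)$, each in one $\Spinc$ structure.

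These identifications are induced by births and by two-handles disjoint from $K\cup\mu$. All the intermediate three-manifolds are rational homology spheres, so $\Spinc$ structures glue uniquely. By the composition law, $F$ is therefore identified with a map of the cobordism $W_{n,k}$ associated to $K\subset Z$. Its $\Spinc$ structure has torsion first Chern class, because the generator of rational second homology is supported away from $P$. Finally, $K$ bounds the same surface of genus $g$ in $Z$ as in $Y$. Proposition \ref{prop:closed} now applies, whatever the value of $s$.
\end{proof}

\section{Verifying the surgery formula}\label{sec:verify}

\subsection{One component}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Put $q=nk+1$ and take $N\ge kq$ large. We construct equivalences between the involutive complexes of $P$ in the following manifolds:
\[
Y_n(K)\xrightarrow{(1)}Y_{q/k}(K)\xrightarrow{(2)}Y_{q/k}(K)\,\#\,S^3_k(O)\;\cong\;Y_{kq}(C)\xrightarrow{(3)}Y_N(C).
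\]
The map (1) is Proposition \ref{prop:slope}.

For the others we use the same proposition with $1$ in place of $k$. It says that a positive integer surgery coefficient which is at least the genus of the knot can be raised by one. The spin structure on both sides is the one twisted by that knot. Applying this $k-1$ times to a split unknot in $Y_{q/k}(K)$, starting from the coefficient $1$, gives (2). Lemma \ref{lem:cable} identifies the target of (2) with $(Y_{kq}(C),\sigma+C)$. It also shows that $kq$ exceeds the genus of a surface for $C$ in the complement of $P$. So we can raise the coefficient of $C$ another $N-kq$ times, which gives (3).

Corollary \ref{cor:large} provides a last equivalence, from $\CFLI(Y_N(C),P,\sigma+C)$ to $\A_C\CFLI(Y,P\cup C,\sigma)$. The composite has degree
\[
\frac{1+(k-1)+(N-kq)+(1-N)}4=\frac{1-nk^2}4. \qedhere
\]
\end{proof}

\subsection{Iterating the formula}

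Theorem \ref{thm:main} shows in particular that $\A_C\CFLI(Y,P\cup C,\sigma)$ is equivalent to a finitely generated free pair over $R_P$. We replace it by such a pair before applying any further operation. Put
\[
\A^+_C\Cc=\A_C\Cc,\qquad\A^-_C\Cc=\bigl(\A_C(\Cc^\vee)\bigr)^\vee,
\]
where the inner dual is over $R_{P\cup C}$ and the outer one over $R_P$. Both operations respect equivalences.

\begin{theorem}\label{thm:links}
Let $P\cup K_1\cup\dots\cup K_\ell\subset Y$ be algebraically split, with $P\neq\emptyset$. Suppose that $K_i$ bounds a surface of genus $g_i$ disjoint from all other components. Let $Y'$ be obtained by surgery on the $K_i$ with nonzero integer coefficients $n_i$, of signs $e_i$. Choose $k_i>0$ with $|n_i|(k_i+1)$ even and at least $2g_i$, and let $C_i$ be the $(k_i,n_ik_i+e_i)$-cable of $K_i$. Then
\[
\CFLI\Bigl(Y',P,\sigma+\sum_ik_iK_i\Bigr)\simeq
\A^{e_\ell}_{C_\ell}\cdots\A^{e_1}_{C_1}\,\CFLI(Y,P\cup C_1\cup\dots\cup C_\ell,\sigma)\,[\delta],
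\]
where $\delta=\frac14\sum_i(n_ik_i^2-e_i)$. Every spin structure on $Y'$ occurs for some choice of $\sigma$ and the $k_i$.
\end{theorem}

\begin{proof}
For $\ell=1$ and $n_1>0$ this is Theorem \ref{thm:main}. For $\ell=1$ and $n_1<0$, apply that theorem in $-Y$ and use \eqref{eq:duality} on both sides.

In general, let $Y''$ be the surgery on $K_1\cup\dots\cup K_{\ell-1}$. It is a rational homology sphere in which $K_\ell$ bounds the same surface as before. The case $\ell=1$ computes the left side by applying $\A^{e_\ell}_{C_\ell}$ to the complex of $P\cup C_\ell\subset Y''$. That complex is computed by induction, with $P\cup C_\ell$ in place of $P$. The genus bounds are unchanged, since the surfaces for $K_1,\dots,K_{\ell-1}$ miss a neighborhood of $K_\ell$.

For the last statement, take $k_i$ large, and odd exactly when $K_i$ belongs to the characteristic sublink of the given spin structure.
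\end{proof}

\subsection{Comparison to other surgery formulas}

The involutive mapping cone formula \cite{HHSZ} treats a knot in an $L$-space, and the involutive dual knot formula \cite{HHSZdual} treats a knot in $S^3$. Theorem \ref{thm:links} has no such hypothesis. It also computes dual knots: when $n=\pm1$, the Seifert longitude of $K$ is isotopic in $Y_n(K)$ to the dual knot, and it may be taken as $P$. Unlike the formula of \cite{NC}, it concerns the Heegaard Floer involutions and needs no plumbing description.

The price is a larger input. The formulas just mentioned start from the complex of $K$, whereas ours starts from the complex of a cable. The extra information takes the place of the flip map and of the homotopies that a mapping cone formula would have to specify. We do not treat manifolds with $b_1>0$.

\section{Computing the involutive complexes}\label{sec:grid}

Theorem \ref{thm:links} reduces Theorem \ref{thm:algorithm} to a computation for links in $S^3$. Hendricks and Manolescu \cite{HM} observed that the involution of a knot in $S^3$ can in principle be computed from a grid diagram, by transposing the grid and then applying grid moves. We give a version for links that keeps all the variables. It is arranged so that the only triangle maps needed are those of commutations.

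\subsection{Grid presentations}

A \emph{grid presentation} of $L\subset S^3$ is a toroidal grid diagram $\G$ together with an ambient isotopy from its link to $L$. Grid moves come with evident isotopies, so they act on presentations. We identify presentations whose isotopies are homotopic through isotopies ending at $L$, and write $\G\sim\G'$ when two presentations are related by commutations alone. We use three standard facts.

\begin{enumerate}
\item Any two presentations of $L$ are related by commutations, stabilizations and destabilizations, which can be found effectively. This is Cromwell's theorem. Its proof in \cite[Appendix B]{OSS} follows a given sequence of Reidemeister moves, and so realizes a given isotopy; see also \cite{DP}.
\item There are four oriented types of stabilization on each component. A stabilization inserts a short edge, which can be slid along its component and past other moves by commutations \cite{OST,DP}. Hence for $a\in\mathbb N^{4|L|}$ the iterated stabilization $S^a\G$ is well defined up to $\sim$, and $S^a$ respects $\sim$.
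\item If $S^a\G\sim S^b\G$, then $a=b$. Indeed, a grid determines two Legendrian links, and the Thurston--Bennequin and rotation numbers of their components count the four types of stabilization \cite{OST}.
\end{enumerate}

The conjugate Heegaard diagram of $\G$ is another presentation $\overline{\G}$ of $L$. Its grid is the transpose of $\G$ with the two kinds of markings exchanged, and its isotopy includes a rotation of $S^3$ exchanging the two solid tori. Conjugation permutes the stabilization types by an involution $\pi$, so that $\overline{S^a\G}\sim S^{\pi a}\overline{\G}$.

\begin{lemma}\label{lem:symmetricGrid}
One can find a presentation $\G$ of $L$, with at least four markings on each component, and a sequence of commutations from $\overline{\G}$ to $\G$.
\end{lemma}

\begin{proof}
Start with any presentation $\G_0$. Facts (1) and (2) give $a,b$ with $S^a\overline{\G}_0\sim S^b\G_0$. Conjugating gives $S^{\pi a}\G_0\sim S^{\pi b}\overline{\G}_0$. Hence
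\[
S^{a+\pi a}\G_0\sim S^{a+\pi b}\overline{\G}_0\sim S^{b+\pi b}\G_0 .
\]
By (3) we have $\pi(a-b)=-(a-b)$. Since $\pi$ permutes the coordinates, $a-b=\pi c-c$ for some integer vector $c$. Adding a constant vector, we may take all entries of $c$ large. Then
\[
\overline{S^c\G_0}\sim S^{\pi c-a}S^a\overline{\G}_0\sim S^{\pi c-a+b}\G_0=S^c\G_0 ,
\]
and we take $\G=S^c\G_0$.
\end{proof}

\subsection{Links in the three-sphere}

\begin{proposition}\label{prop:grid}
For an algebraically split link $L\subset S^3$, the pair $\CFLI(S^3,L)$ can be computed from a diagram of $L$.
\end{proposition}

\begin{proof}
Take $\G$ as in Lemma \ref{lem:symmetricGrid}. Assign $\Uc_j$ to every $O$-marking and $\Vc_j$ to every $X$-marking on the $j$th component. The Floer complex $C(\G)$ of this multi-based link is a finite free complex over $R_L$ whose differential counts empty rectangles \cite{MOS}. The map $\eta$ transposes generators, and the transition map for a commutation counts empty pentagons \cite{MOST,Sarkar}.

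We can therefore compute the skew-linear endomorphism $\theta$ of $C(\G)$ obtained by following $\eta$ with the commutation maps. By naturality $\theta\simeq\rho\eta$, where $\rho$ is induced by rotating each component along itself. We find the amount of rotation by following one marked point on each component through the isotopies above.

It remains to pass to two basepoints per component. Dividing sets on the cylinders $L\times I$ induce maps between the complexes for different sets of basepoints \cite{ZemTQFT}. Choose dividing sets that add and remove the extra basepoints, inducing
\[
i\colon\CFL(S^3,L)\to C(\G),\qquad p\colon C(\G)\to\CFL(S^3,L),
\]
such that the dividing set of $pi$ is isotopic to the product. Then $pi\simeq\mathrm{id}$. The map $e=ip$ is induced by a dividing set. By conjugation invariance we can move $\eta$ past $p$, so
\[
i\,\iota_L\,p\simeq e'\theta,
\]
where $e'$ is induced by another explicit dividing set. On each annulus, the dividing sets for $e$ and $e'$ have two arcs running from end to end, some boundary-parallel arcs, and no closed curves.

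Any such shaded annular diagram is a product of elementary ones, each having a single cup and cap around one basepoint. This is the diagrammatic description of the affine Temperley--Lieb algebra \cite{FG}, and a factorization can be found by search. The elementary diagram at a basepoint induces the basepoint action $\Phi_w$ or $\Psi_z$ \cite{ZemTQFT,ZemSum}. On $C(\G)$ this action counts the empty rectangles containing that marking, with one power of its variable removed. Hence $e$ and $e'$ are computable.

The grading-preserving endomorphisms of $C(\G)$ form a finite set, so some power $e^m$ is idempotent. We have $e^m\simeq e$ because $pi\simeq\mathrm{id}$. The image of $e^m$ is a graded free summand, which $p$ maps to $\CFL(S^3,L)$ by a homotopy equivalence. With the involution $e^me'\theta$, it is the required pair.
\end{proof}

\subsection{The algorithm}

\begin{proof}[Proof of Theorem \ref{thm:algorithm}]
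It suffices to treat a null-homologous knot $P\subset Y$, since the unknot gives $(CF^-(Y),\iota)$. Choose a spin structure inducing $\sfk$.

By Ohtsuki's diagonalization theorem \cite[Corollary 2.5]{Ohtsuki}, the connected sum $Y'$ of $Y$ with suitable lens spaces $S^3_{m_j}(O)$ is integer surgery on an algebraically split link in $S^3$. The coefficients are nonzero because $b_1(Y')=0$. Since $P$ is null-homologous, we can slide it over the surgery curves until all its linking numbers with them vanish. Such a description exists, so it can be found by enumerating the $m_j$ and sequences of Kirby moves.

Give each lens space the spin structure $\sigma_{S^3}+O$. Step (2) in the proof of Theorem \ref{thm:main}, together with \eqref{eq:duality}, shows that adding this summand changes the involutive complex of $P$ only by the grading shift $\operatorname{sign}(m_j)(|m_j|-1)/4$. So it is enough to compute in $Y'$.

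Seifert's algorithm, followed by tubing along the other components, gives the genus bounds $g_i$. Choose the $k_i$ as in Theorem \ref{thm:links}, and compute the involutive complex of the cabled link by Proposition \ref{prop:grid}.

Finally we must carry out the operations $\A^\pm_C$. Dualizing a finite complex is immediate, so the only issue is to find a finitely generated model of $\A_C\Cc$. This complex is finitely generated and free over $R_P[\Uc_C\Vc_C]$. A homogeneous chain map $f$ to it from a finite free $R_P$-complex is a homotopy equivalence exactly when it becomes a quasi-isomorphism on setting the variables of $R_P$ to zero. This can be tested by a Smith normal form computation over $\F[\Uc_C\Vc_C]$. Such an $f$ exists by Theorem \ref{thm:main}, so enumeration finds one. Transferring the involution across $f$ is a finite problem in linear algebra, because all graded pieces are finite-dimensional.
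\end{proof}

The grids of the cabled links are large, and we make no claim that this algorithm is efficient.

\section{An example where the lattice involution differs}\label{sec:example}

Let $K$ be the connected sum of three right-handed trefoils. The tree $G$ of Theorem \ref{thm:example} describes $Y_G=S^3_{-1}(K)$: each trefoil makes the weight of the central vertex $6$ less than the Seifert framing \cite[Section 9]{NC}. For a complex over $\F[U]$ with an involution, $\underline d$ is the largest degree of a homology class that is fixed by the involution and is not $U$-torsion \cite{HMZ}. Thus the last sentence of Theorem \ref{thm:example} follows from the two calculations below.

\subsection{The Heegaard Floer involution}

The complex of the trefoil has generators $a,b,c$ in bigradings $(0,-2)$, $(-1,-1)$ and $(-2,0)$, with $\partial b=\Uc a+\Vc c$. Its involution fixes $b$ and exchanges $a$ with $c$. The basepoint actions are $\Phi(b)=a$ and $\Psi(b)=c$, and they vanish on $a$ and $c$.

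The complex of $K$ is generated by the words of length three in $a,b,c$. Zemke's formula \cite[Theorem 1.1]{ZemSum} gives the involution on a connected sum as $(1+\Phi\otimes\Psi)(\iota\otimes\iota)$. Applying it twice yields
\[
\iota_K=(1+\Phi_1\Psi_2+\Phi_1\Psi_3+\Phi_2\Psi_3)\,r,
\]
where $r$ exchanges the letters $a$ and $c$ and subscripts indicate positions. The terms with four basepoint actions vanish, since each action removes a letter $b$.

For any knot in $S^3$, the involutive complex of $+1$-surgery is locally equivalent to the Alexander grading zero part of its involutive knot complex \cite[Section 1]{HHSZ}. Apply this to the mirror of $K$ and dualize. We find $\underline d(Y_G)=\underline d(D)$, where $D$ is the $\F[U]$-dual of the Alexander grading zero part of the complex of the mirror.

The complex $D$ is freely generated over $\F[U]$ by the same words, and the degree of a word is the larger of its two Maslov gradings. A word containing $i$ letters $a$, $j$ letters $c$ and $m$ letters $b$ has degree
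\[
-m-2\min(i,j).
\]
The differential and the involution are given by the formulas above, with the powers of $U$ dictated by the degrees.

Let $z$ be the sum of the six words containing exactly two letters $b$. It has degree $-2$. Since $\partial(bbb)=Uz$, it is a cycle representing a torsion class. We have $r(z)=z$, and so
\[
\iota_K(z)=z+(aca+acc)+(aac+acc)+(aac+cac)=z+aca+cac .
\]
The word $aca$ is a non-torsion cycle of degree $-2$, and $\iota_K(aca)=cac$. Therefore $z+aca$ is a non-torsion cycle of degree $-2$ fixed by $\iota_K$.

Non-torsion classes have even degree at most zero. In degree zero the only ones are $aaa$ and $ccc$, which are distinct and are exchanged. Hence $\underline d(Y_G)=-2$.

\subsection{The lattice involution}

Lattice homology is the direct sum of the groups $H_m(S_t;\F)$, where $S_t$ is the union of the lattice cubes of height at least $t$ and $H_m(S_t;\F)$ lies in degree $t+m$. The map $\Ic$ is a point reflection of the lattice, so it preserves each of these groups. The groups with $m>0$ consist of torsion classes, and a class in $H_0(S_t;\F)$ is non-torsion exactly when it is a sum of an odd number of components. A fixed non-torsion class of degree $t$ therefore exists only if $\Ic$ preserves some component of $S_t$.

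We use the description of the lattice in \cite[Section 7.3]{NC}. Slice it along the coordinate of the central vertex. The slabs between consecutive slices are indexed by the Alexander gradings of $K$. The reflection preserves the slab of index zero and exchanges its two sides, so an invariant component of $S_t$ must contain a cube of that slab.

For $-1$-surgery, the height function on this slab is $\min(h_U,h_V)$, where $h_U$ and $h_V$ are the two height functions on the knot lattice space of $K$. That space is equivalent, as a doubly filtered space, to a product of three intervals, each with endpoints at heights $(0,-2)$ and $(-2,0)$ \cite[Sections 7.2 and 8.3]{NC}. Every cell of the product has $h_U+h_V\le-6$. Both heights are even, so $\min(h_U,h_V)\le-4$. Hence $S_t$ has no invariant component when $t>-4$, and the lattice value of $\underline d$ is at most $-4$. This proves Theorem \ref{thm:example}. \qed

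\medskip
In the calculation of $\iota_K$, the number of letters $b$ in a word is the dimension of the corresponding cube. The discrepancy comes from the terms $\Phi_i\Psi_j$, which carry the two-dimensional cycle $z$ to the zero-dimensional cycle $aca+cac$. No map of filtered spaces has this effect on homology.

\begin{thebibliography}{99}

\bibitem{DHST} I. Dai, J. Hom, M. Stoffregen and L. Truong, \emph{An infinite-rank summand of the homology cobordism group}, Duke Math. J. 172 (2023).

\bibitem{DM} I. Dai and C. Manolescu, \emph{Involutive Heegaard Floer homology and plumbed three-manifolds}, J. Inst. Math. Jussieu 18 (2019).

\bibitem{DP} I. Dynnikov and M. Prasolov, \emph{An algorithm for comparing Legendrian knots}, preprint (2023).

\bibitem{FG} C. K. Fan and R. M. Green, \emph{On the affine Temperley--Lieb algebras}, J. London Math. Soc. 60 (1999).

\bibitem{Gordon} C. McA. Gordon, \emph{Dehn surgery and satellite knots}, Trans. Amer. Math. Soc. 275 (1983).

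\bibitem{HHSZ} K. Hendricks, J. Hom, M. Stoffregen and I. Zemke, \emph{Surgery exact triangles in involutive Heegaard Floer homology}, arXiv:2011.00113.

\bibitem{HHSZdual} K. Hendricks, J. Hom, M. Stoffregen and I. Zemke, \emph{An involutive dual knot surgery formula}, arXiv:2205.12798.

\bibitem{HL} K. Hendricks and R. Lipshitz, \emph{Involutive bordered Floer homology}, Trans. Amer. Math. Soc. 372 (2019).

\bibitem{HMa} K. Hendricks and A. Mallick, \emph{A note on cables and the involutive concordance invariants}, preprint (2024).

\bibitem{HM} K. Hendricks and C. Manolescu, \emph{Involutive Heegaard Floer homology}, Duke Math. J. 166 (2017).

\bibitem{HMZ} K. Hendricks, C. Manolescu and I. Zemke, \emph{A connected sum formula for involutive Heegaard Floer homology}, Selecta Math. 24 (2018).

\bibitem{JTZ} A. Juh\'asz, D. Thurston and I. Zemke, \emph{Naturality and mapping class groups in Heegaard Floer homology}, Mem. Amer. Math. Soc. 273 (2021).

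\bibitem{MO} C. Manolescu and P. Ozsv\'ath, \emph{Heegaard Floer homology and integer surgeries on links}, arXiv:1011.1317.

\bibitem{MOS} C. Manolescu, P. Ozsv\'ath and S. Sarkar, \emph{A combinatorial description of knot Floer homology}, Ann. of Math. 169 (2009).

\bibitem{MOST} C. Manolescu, P. Ozsv\'ath, Z. Szab\'o and D. Thurston, \emph{On combinatorial link Floer homology}, Geom. Topol. 11 (2007).

\bibitem{MOT} C. Manolescu, P. Ozsv\'ath and D. Thurston, \emph{Grid diagrams and Heegaard Floer invariants}, arXiv:0910.0078.

\bibitem{NC} S. Niemi-Colvin, \emph{An iterable surgery formula on involutive knot lattice homotopy}, arXiv:2407.15274.

\bibitem{Ohtsuki} T. Ohtsuki, \emph{A polynomial invariant of rational homology 3-spheres}, Invent. Math. 123 (1996).

\bibitem{OSS} P. Ozsv\'ath, A. Stipsicz and Z. Szab\'o, \emph{Grid homology for knots and links}, Math. Surveys Monogr. 208, Amer. Math. Soc., 2015.

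\bibitem{OSknots} P. Ozsv\'ath and Z. Szab\'o, \emph{Holomorphic disks and knot invariants}, Adv. Math. 186 (2004).

\bibitem{OSnorm} P. Ozsv\'ath and Z. Szab\'o, \emph{Link Floer homology and the Thurston norm}, J. Amer. Math. Soc. 21 (2008).

\bibitem{OST} P. Ozsv\'ath, Z. Szab\'o and D. Thurston, \emph{Legendrian knots, transverse knots and combinatorial Floer homology}, Geom. Topol. 12 (2008).

\bibitem{Sarkar} S. Sarkar, \emph{Moving basepoints and the induced automorphisms of link Floer homology}, Algebr. Geom. Topol. 15 (2015).

\bibitem{Wu} Z. Wu, \emph{A cabling formula for the $\nu^+$ invariant}, Proc. Amer. Math. Soc. 144 (2016).

\bibitem{ZemTQFT} I. Zemke, \emph{Link cobordisms and functoriality in link Floer homology}, J. Topol. 12 (2019).

\bibitem{ZemSum} I. Zemke, \emph{Connected sums and involutive knot Floer homology}, Proc. London Math. Soc. 119 (2019).

\bibitem{ZemLattice} I. Zemke, \emph{The equivalence of lattice and Heegaard Floer homology}, arXiv:2111.14962.

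\end{thebibliography}

\end{document}
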